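# Bordism of exotic homology manifolds and Steenrod's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Spivak fibration of an ENR homology manifold of Quinn index $i$ lifts canonically to a space $BH_i$, with $BH_1=BSTOP$. In dimensions at least 6, the bordism theory of these homology manifolds is represented by the Thom spectrum of $BH_i$. It follows that every integral homology class is carried by a closed homology manifold.

## 1 Introduction

In this paper a *homology manifold* is a compact oriented ENR homology manifold. Its boundary, if any, is also required to be one. Quinn [17, 18] attached to a connected homology manifold an index in $1+8\mathbb Z$, which in high dimensions is 1 exactly for the cell-like images of manifolds. Bryant, Ferry, Mio and Weinberger [2] realized every index in dimensions at least 6 by repeatedly regluing manifolds along controlled homotopy equivalences. Mio and Ranicki [14] wrote down the quadratic form behind the first regluing over a torus.

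The general theory of these spaces was built on the assertion of Ferry and Pedersen [6, Theorem 16.6] that their Spivak fibrations have canonical TOP reductions. It underlies the surgery classification in [2]. It also underlies the work of Johnston [9] and Johnston–Ranicki [10], according to which each index contributes one copy of topological bordism to homology manifold bordism. Hebestreit, Land, Weiss and Winges [7] showed that the assertion is incompatible with the main theorem of [2], and the erratum [3] retains the existence theorem only when a reduction is given. This leaves open what normal structure a homology manifold has, and hence how homology manifolds are classified. See Land and Volpe [13] for a recent account.

Our main goal is to identify this structure and prove the Pontrjagin–Thom theorem for it. Every oriented spherical fibration has a Thom class in the normal $L$-theory of $\mathbb Z$. Let $BH_i$ classify the fibrations with a lift of this class to symmetric $L$-theory which has degree $i$ on each fibre. Let $MH_i$ be its Thom spectrum. Write $\Omega_n^{H,i}(K)$ for the bordism group of closed homology $n$-manifolds of index $i$ mapping to a CW complex $K$.

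**Theorem 8.1.** *The Spivak fibration of a homology manifold of index $i$ has a canonical lift to $BH_i$. For $n\geq6$ the resulting map*
$$\Omega_n^{H,i}(K)\longrightarrow\pi_n(MH_i\wedge K_+)$$
*is an isomorphism. There is a map $MSTOP\to MH_i$ which is an equivalence after inverting $i$.*

So the groups calculated in [9, 10] are correct away from the index. At primes dividing the index the theory is different. Steenrod asked whether every homology class is the image of the fundamental class of a closed manifold. Thom [21] showed that this holds up to dimension 6 and fails in dimension 7. For homology manifolds it always holds.

**Theorem 9.1.** *For each $n\geq 6$ there is an odd integer $D_n$ with the following property. If $i\equiv1\pmod 8$ is divisible by $D_n$, then for every CW complex $K$, every class in $H_n(K;\mathbb Z)$ is carried by a closed homology manifold of index $i$. Conversely, if $z$ is carried by one of index $i$, then $iz$ lifts to $ko_n(K)[1/2]$.*

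For example, Thom's 7-dimensional class is carried by a homology manifold of index $i$ precisely when $3\mid i$. No manifold maps to such a homology manifold with degree one, so [6, Theorem 16.6] is false, as [7] expected.

The same construction gives the surgery exact sequence. For a connected oriented simple Poincaré complex $X$, let $\mathcal S^H(X)$ be the set of simple homotopy equivalences from closed homology manifolds to $X$, modulo $s$-cobordism. Let $\mathcal N^H(X)$ be the set of homotopy classes of lifts of its Spivak fibration to $BH=\coprod_i BH_i$.

**Theorem 10.1.** *If $X$ has formal dimension $n\geq6$ and fundamental group $\pi$, there is an exact sequence*
$$H_{n+1}(X;\mathbb L)\to L^s_{n+1}(\mathbb Z\pi)\to\mathcal S^H(X)\to\mathcal N^H(X)\to L^s_n(\mathbb Z\pi).$$

The construction in [2] starts from a degree one normal map from a manifold, which need not exist. We start instead from about $n/4$ manifolds with incompatible normal bundles, and glue them along controlled homotopy equivalences. This is a controlled form of the patch spaces of Jones [11]; the relevance of two-patch structures is pointed out in [7]. We then move the whole surgery kernel into one patch, where surgery on manifolds applies. The regluing operation and the passage to the limit come from [2].

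Sections 2–4 contain background and the definition of the canonical lift. Sections 5–7 construct the homology manifolds, and Sections 8–10 prove the three theorems. None of the results we quote depends on [6, Theorem 16.6].

## 2 The spaces $BH_i$

Spherical fibrations are stable and oriented. For a fibration $\nu$ over $W$, write $W^\nu$ for the Thom spectrum, with Thom class in degree 0. Put $\Omega_d(W,W')=\pi_d(W^\nu,W'^\nu)$.

The 4-periodic quadratic, symmetric and normal $L$-spectra of $\mathbb Z$ form a cofibration
$$\mathbb L\to\mathbb L^\bullet\to\widehat{\mathbb L}.$$
On $\pi_0$ this is $\mathbb Z\xrightarrow{8}\mathbb Z\to\mathbb Z/8$. The homotopy groups of $\widehat{\mathbb L}$ are finite 2-groups, and $\Omega^\infty\mathbb L\simeq\mathbb Z\times G/TOP$. There is a natural Thom class $W^\nu\to\widehat{\mathbb L}$, equal to 1 on each fibre (Ranicki [20, Section 16]; see also [7, 12]). Let $\theta(\nu)\colon W^\nu\to\Sigma\mathbb L$ be its boundary.

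**Definition 2.1.** An *$H$-structure* on $\nu$ is a lift of this Thom class to $\mathbb L^\bullet$, or equivalently a null-homotopy of $\theta(\nu)$. Its *index* is its degree on a fibre.

If $H$-structures exist, their homotopy classes form a torsor under $[W^\nu,\mathbb L]$. The Thom spectrum functor preserves homotopy colimits, so $H$-structures are classified by a fibration $BH\to BSG$ with fibre $\Omega^\infty\mathbb L$. It has one component $BH_i$ for each index $i\equiv1\pmod8$.

**Lemma 2.2.** *There is a map $BSTOP\to BH_i$ over $BSG$ which is 3-connected and is an equivalence after inverting $i$.*

*Proof.* For $i=1$ there is an equivalence, by [20, Section 16]. The spectrum $\mathbb L$ is a module over $\mathbb L^\bullet$. So we can map $BH_1$ to $BH_i$ by adding to each structure $u$ the class $\frac{i-1}{8}E_8\cdot u$. This multiplies the homotopy groups of the fibre $G/TOP$ by $i$. Those groups are $0,\mathbb Z/2,0,\mathbb Z$ in degrees $1,2,3,4$, and $i$ is odd. ∎

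Call $\nu$ *reducible* over a space if it has a PL reduction there.

**Lemma 2.3.** *Let $X$ be a finite polyhedron homotopy equivalent to a complex of dimension at most $n$, and suppose $\nu$ has an $H$-structure. Then $X$ is a union of subpolyhedra $U_0,\dots,U_m$, with $m=\lfloor n/4\rfloor$, over each of which $\nu$ is reducible.*

*Proof.* Such covers pull back, so assume $\dim X\leq n$. Map the barycentric subdivision of $X$ simplicially to $\Delta^m$ by sending the barycentre of a $j$-simplex to the vertex $\lfloor j/4\rfloor$. Let $U_v$ be the preimage of the dual cell of $v$. It deforms to the preimage of $v$, which has dimension at most 3. Now use Lemma 2.2 and the fact that $BSPL\to BSTOP$ is 3-connected. ∎

## 3 Controlled surgery

Let $B$ be a compact metric ENR. We use $\delta$-Poincaré complexes and $\delta$-homotopy equivalences over $B$ as in [14, Section 10].

A map $W'\to W$ over $B$ is *$j$-connected with control $\delta$* if every relative complex of dimension at most $j$ in $(W,W')$ deforms into $W'$ by a $\delta$-homotopy. A complex is *$\delta$-$UV^1$* if its map to $B$ is 2-connected with control $\delta$. A map of pairs $(W,W^0)\to(U,U^0)$ is *$j$-connected* if $W\cup_{W^0}U^0\to U$ is. Unions along maps are homotopy pushouts.

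The words *fine* and *small* abbreviate the usual quantifiers: for each size $\epsilon$ of output there is a size $\delta$ of input which suffices, depending only on $\epsilon$, $B$ and the dimensions. Every construction below has a number of steps bounded in terms of the dimensions, so the constants can be chosen by working backwards.

We use the following standard facts (Quinn [16], Ferry [5]).

- A map is finely $j$-connected exactly when its target is obtained from its source, up to fine equivalence, by attaching small cells of dimension greater than $j$.
- The Hurewicz and Whitehead theorems hold with control for finely $UV^1$ complexes, and fine equivalences between them are simple.
- Being finely $UV^1$ or finely Poincaré is preserved by gluing along subcomplexes with the same property.
- A normal map from a $d$-manifold, $d\geq5$, to any finite complex can be made finely $\lfloor d/2\rfloor$-connected by surgery rel boundary.
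- A compact ENR is the image of a finite polyhedron under a cell-like map. So these notions extend to compact ENRs.

A homology manifold satisfies Poincaré duality on each open set. It is therefore finely Poincaré under any control map.

**Theorem 3.1** (Pedersen–Quinn–Ranicki [15], Ferry [5]; see [8, Theorem 3.1] for Poincaré targets).

(i) *There are $\epsilon_0>0$ and $\kappa>1$ such that, for $\kappa\delta\leq\epsilon\leq\epsilon_0$, assembly identifies $H_d(B;\mathbb L)$ with the group of $d$-dimensional quadratic Poincaré $\mathbb Z$-complexes of radius $\delta$ over $B$, modulo cobordisms of radius $\epsilon$.*

(ii) *Let $f\colon(M,\partial M)\to(P,\partial P)$ be a degree one normal map from a PL manifold of dimension $d\geq5$ to a finely Poincaré pair. Suppose $P$ is finely $UV^1$ and $f$ is a fine equivalence on the boundary. If the obstruction $\sigma(f)\in H_d(B;\mathbb L)$ vanishes, then $f$ is normally bordant rel boundary to a fine equivalence.*

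(iii) *Let $N$ be a closed, finely $UV^1$, PL manifold of dimension $d-1\geq5$. Every $x\in H_d(B;\mathbb L)$ is the obstruction of a normal map $(V;N,N')\to N\times I$ which is the identity on $N$ and a fine equivalence on $N'$.*

Attaching $V$ to a manifold with boundary $N$ will be called *twisting by $x$*.

The obstruction $\sigma(f)$ is the class of the quadratic kernel of $f$, formed over the dual cells of a fine triangulation. In [15] it is defined instead by a form or formation on small spheres. Ranicki's identification of the two [19] applies with control. Indeed, the intersection numbers of small spheres are integers, and their self-intersections are integers or integers mod 2, so both can be computed with the control forgotten. In odd dimensions the formation consists of such a form on the boundary of a neighbourhood of the spheres, with its two kernel lagrangians.

We also need the controlled form of the Bestvina–Walsh theorem.

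**Theorem 3.2** ([2, Section 4], [1]). *For each $\epsilon>0$ there is $\delta>0$ with the following property. Let $M$ be a compact manifold of dimension at least 5, let $X$ be a finite polyhedron over $B$, and let $g\colon M\to X$ be 2-connected with control $\delta$ over $B$. Then $g$ is $\epsilon$-homotopic over $B$, rel $\partial M$, to a map which is $\eta$-$UV^1$ over $X$ for every $\eta>0$.*

## 4 The canonical structure

A *normal pair* of dimension $d$ is a finite pair $(Y,\partial Y)$ with a fibration $\nu$ and a class $\rho\in\Omega_d(Y,\partial Y)$. A Poincaré pair is always taken with its Spivak fibration and Spivak class.

Ranicki [20, Sections 2, 9, 14–16] associates to a normal pair a $(d-1)$-dimensional quadratic Poincaré pair over the dual cells of $Y$; details are in [12]. We call it the *defect*. Its underlying complex is the desuspended mapping cone of cap product with the homology class of $\rho$. The defect of the mapping cylinder of a normal map of Poincaré pairs is the quadratic kernel.

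The construction applies to normal ads. It thus defines a map of spectra $Y^\nu\to\Sigma Y_+\wedge\mathbb L$, which is the Thom diagonal followed by $\theta(\nu)$. Consequently the defect has class $\theta(\nu)\cap\rho$. Moreover, an $H$-structure $u$ provides a null-cobordism $N_u$ of the defect of every normal ad over $Y$, compatibly with faces. Changing $u$ by $b\in[Y^\nu,\mathbb L]$ changes $N_u$ by $b\cap\rho$.

Now let $A\to B$ be a map of compact ENRs. Suppose $(Y,\partial Y)$ is finely Poincaré over $B$, and $\partial Y$ is finely Poincaré over $A$, compatibly. The defect is then finely contractible, so $N_u$ becomes a finely controlled quadratic Poincaré pair. By Theorem 3.1(i) and the five lemma it has a class
$$e(Y)\in H_d(B,A;\mathbb L).$$

If $Y$ is only assumed to be a simple Poincaré pair over $\mathbb Z\pi$, the same construction gives a class in the relative group of $H_d(A;\mathbb L)\to L_d^s(\mathbb Z\pi)$. When both classes are defined, they correspond under assembly.

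**Proposition 4.1.** *With a suitable sign convention, both versions of $e$ have the following properties.*

(a) *The class $e(Y)$ is natural in the control spaces and invariant under fine equivalences, and $\partial e(Y)=e(\partial Y)$. It is invariant under finely Poincaré bordisms rel boundary over which $u$ extends.*

(b) *Changing $u$ by $b$ changes $e(Y)$ by the image of $\pm b\cap\rho$.*

(c) *Let $f\colon Y'\to Y$ be a degree one normal map which is a fine equivalence on the boundary, and give $Y'$ the induced $H$-structure. Then $e(Y')-e(Y)$ is the image of $\sigma(f)$.*

*Proof.* Parts (a) and (b) are the properties of $N_u$ just listed. For (c), apply $N_u$ to the mapping cylinder of $f$. The defects of the two ends are contractible, so we obtain a cobordism from the kernel of $f$ to the difference of the null-cobordisms on the ends. ∎

**Corollary 4.2.** *The Spivak fibration of a homology $n$-manifold $Y$ has an $H$-structure, unique up to homotopy, for which $e(Y)=0$ in $H_n(Y,\partial Y;\mathbb L)$. It restricts to the corresponding structure on $\partial Y$.*

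*Proof.* By Spanier–Whitehead duality, cap product with $\rho$ is an isomorphism
$$[Y^\nu,\Sigma^j\mathbb L]\cong H_{n-j}(Y,\partial Y;\mathbb L).$$
The defect is finely contractible over $Y$, so $\theta(\nu)\cap\rho=0$ and an $H$-structure exists. Now apply (b), and then (a). ∎

We call this the *canonical structure*. Its index is Quinn's index in its algebraic form, the degree-zero component of the local $L$-theory fundamental class [20, Section 25].

**Lemma 4.3.** *Let $(P,\partial P)$ be a finely Poincaré pair of dimension at least 6 with an $H$-structure, with $P$ and $\partial P$ finely $UV^1$. Every degree one normal map $(M,\partial M)\to(P,\partial P)$ is normally bordant to a fine equivalence of pairs.*

*Proof.* This is the controlled $\pi$–$\pi$ theorem. The obstruction on the boundary is $e(\partial M)-e(\partial P)$, which is zero because both terms bound. Make the boundary map a fine equivalence, cancel the remaining obstruction by a twist, and apply Theorem 3.1(ii). ∎

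## 5 Patch models

**Definition 5.1.** A *datum* of dimension $n$ consists of:

- a finite polyhedron $X$ with a fibration $\nu$ and an $H$-structure $u$;
- a closed homology $(n-1)$-manifold $A$, possibly empty, with a map $A\to X$ under which $(\nu,u)$ pulls back to its Spivak fibration and canonical structure;
- a class $\rho\in\Omega_n(X,A)$ whose boundary is the Spivak class of $A$;
- a cover of $X$ by subpolyhedra $U_0,\dots,U_m$ over which $\nu$ is reducible, where $1\leq m\leq n-5$, and $m\leq n-6$ if $A\neq\emptyset$.

By Lemma 2.3 the cover exists if $X$ has homotopy dimension at most $n$, provided $n\geq6$, or $n\geq7$ when $A\neq\emptyset$.

A *fine model* is an $n$-dimensional polyhedral pair $(Y,\partial Y)$ with a normal map to $(X,A)$ carrying its Spivak class to $\rho$. We require $Y$ to be finely Poincaré and finely $UV^1$ over $X$, and $\partial Y\to A$ to be a fine equivalence over $A$. The maps need only commute up to a small homotopy. The model is *balanced* if $e(Y)=0$ in $H_n(X,A;\mathbb L)$.

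**Proposition 5.2.** *Every datum has arbitrarily fine balanced models.*

This section and the next should be read first with $A=\emptyset$. That case is then used to prepare the boundary in the general case. Control is over $X$ unless stated otherwise.

### 5.1 Preparation

Subdivide $X$ finely and add its 2-skeleton to each $U_v$. The reductions extend, because $G/PL$ is simply connected. All intersections of the $U_v$ are now finely $UV^1$.

Suppose $A\neq\emptyset$. Take a finite polyhedron with a cell-like map to $A$, and pull the cover back to it. This gives a closed datum of dimension $n-1$. By Proposition 6.1, with control space $A$, we can replace it by a polyhedron $A'$ which is finely equivalent to $A$ over $A$ and is *patched*. This means that $A'$ is a union of subpolyhedra $A_0,\dots,A_m$, mapping to $U_0,\dots,U_m$ after a small homotopy. Each intersection of the $A_v$ is finely $UV^1$ and finely Poincaré over $A$, with boundary the union of the deeper intersections.

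Let $J=\{1,\dots,m\}$. For nonempty $\sigma\subseteq J$ put
$$U_\sigma=\bigcap_{v\in\sigma}U_v,\qquad U_\sigma^0=U_\sigma\cap U_0,\qquad d_\sigma=n+1-|\sigma|\geq6.$$
Define $A_\sigma$ and $A^0_\sigma$ in the same way.

**Lemma 5.3.** *Let $q\geq3$. Let $(M,F)\to(U,U^0)$ be a finely $q$-connected map of pairs of finely $UV^1$ complexes, with $M\to U$ and $F\to U^0$ finely $(q-1)$-connected. Then there are finitely many small discs $(D^q,S^{q-1})\to(M,F)$ with the following properties. Each has a small homotopy in $U$, rel boundary, into $U^0$. If $F^+$ is $F$ with these discs attached, then $(M,F^+)\to(U,U^0)$ is finely $(q+1)$-connected.*

*Proof.* Build $U^0$ from $F$, and $U$ from $M$, by small cells of dimension at least $q$. The chain complex $R$ of $(U,M\cup_FU^0)$ is the mapping cone of
$$\phi\colon C(U^0,F)\to C(U,M).$$
It starts in degree $q$ and has a small contraction $s$ in that degree. So its $(q+1)$-cycles are generated by the small cycles $b-s\partial b$, where $b$ runs over a basis.

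Such a cycle is a pair $(x,y)$ with $x\in C_q(U^0,F)$, $y\in C_{q+1}(U,M)$ and $\phi x=\partial y$. By the Hurewicz theorem, $x$ is represented by a small disc in $(U^0,F)$. Likewise $y$ is represented by a small $(q+1)$-disc in $U$. The boundary of the latter consists of a hemisphere in $M$ and a hemisphere representing
$$\partial y\in C_q(U,M)=\pi_q(M\cup\{q\text{-cells}\},M).$$
After a homotopy, the second hemisphere is the disc representing $x$. The first hemisphere is then a disc of the required kind, and attaching it to $F$ kills $(x,y)$. Do this for all the generators and apply the Hurewicz theorem again. ∎

### 5.2 All patches but one

We construct pairs $(Y_\sigma,Y_\sigma^0)\supseteq(A_\sigma,A_\sigma^0)$ mapping to $(U_\sigma,U_\sigma^0)$, with $Y_\sigma\cap Y_\tau=Y_{\sigma\cup\tau}$. Write
$$G_\sigma=A_\sigma\cup\bigcup_{\tau\supsetneq\sigma}Y_\tau,\qquad G^0_\sigma=A^0_\sigma\cup\bigcup_{\tau\supsetneq\sigma}Y^0_\tau,$$
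and put $Y_+=\bigcup Y_\sigma$ and $Z=\bigcup Y^0_\sigma$.

**Lemma 5.4.** *These pairs can be chosen with the following properties, where $d=d_\sigma$ and $a=\lfloor d/2\rfloor$.*

(i) *$Y_\sigma$ is the union of a PL $d$-manifold $M_\sigma$, with boundary $G'_\sigma\cup F_\sigma$, and the mapping cylinder of a fine equivalence $(G'_\sigma,\partial G'_\sigma)\to(G_\sigma,G_\sigma^0)$. The face $Y^0_\sigma$ is the union of $F_\sigma$ and the boundary cylinder. Both $Y_\sigma$ and $Y_\sigma^0$ are finely $UV^1$.*

(ii) *$(Y_\sigma,Y^0_\sigma)\to(U_\sigma,U^0_\sigma)$ is finely $(a+1)$-connected. If $d$ is odd, then $Y_\sigma\to U_\sigma$ and $Y^0_\sigma\to U^0_\sigma$ are finely $a$-connected.*

(iii) *$\rho$ lifts to $\Omega_n(Y_+\cup_ZU_0,A')$, inducing the Spivak classes of the $Y_\sigma$.*

By (i), each $(Y_\sigma;G_\sigma,Y^0_\sigma)$ is a finely Poincaré triad.

*Proof.* We use downward induction on $\sigma$. Consider the diagram of pairs which is $(Y_\tau,Y_\tau^0)$ for the sets $\tau$ already treated and $(U_\tau,U^0_\tau)$ for the others. Its homotopy colimit lies over the simplex spanned by $J$. At the start, $\rho$ gives a class in this homotopy colimit, relative to $A_1\cup\dots\cup A_m$, by excision. We maintain a lift of this class which induces the Spivak classes of the $Y_\tau$ already built.

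Let $\sigma$ be next. Collapsing the complement of its open star gives a class
$$\rho_\sigma\in\Omega_d(U_\sigma,G_\sigma\cup U^0_\sigma),$$
whose boundary is the Spivak class of $(G_\sigma,G^0_\sigma)$. Since $\nu$ is reducible over $U_\sigma$, transversality represents $\rho_\sigma$ by a manifold triad
$$(M;G',F)\to(U_\sigma;G_\sigma,U^0_\sigma).$$
We make three modifications, none of which changes $\rho_\sigma$.

*First,* make $(G',\partial G')\to(G_\sigma,G^0_\sigma)$ a fine equivalence by Lemma 4.3. If $\sigma\neq J$, the target has dimension at least 6. Both $G_\sigma$ and $G_\sigma^0$ are finely $UV^1$: the deeper pieces are, and adding $A_\sigma$ or $A_\sigma^0$ attaches only small cells of dimension at least 2. If $\sigma=J$, the target is $(A_J,A_J^0)$. It is empty or has dimension $n-m\geq6$, and we apply the lemma over $A$.

*Second,* do surgery on $F$ and then on $M$, away from $G'$. This makes $F\to U^0_\sigma$ finely $\lfloor(d-1)/2\rfloor$-connected and $M\to U_\sigma$ finely $a$-connected. The map of pairs is then finely $a$-connected.

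*Third,* apply Lemma 5.3 with $q=a$. The discs can be taken disjointly embedded and disjoint from $G'$. For odd $d$ this is general position. For even $d$, pipe each double point across $F$ as in the proof of the $\pi$–$\pi$ theorem [22, Chapter 4]. The arcs and 2-discs used for this are small, because $M$ and $F$ are finely $UV^1$.

Let $T$ be a thin regular neighbourhood of the discs. Use their homotopies to deform $F\cup T$ into $U^0_\sigma$. Let $M_\sigma$ be the closure of $M\setminus T$, and let $F_\sigma$ be the new face replacing $F$. Then
$$M_\sigma\cup_{F_\sigma}U^0_\sigma\simeq M\cup_{F\cup T}U^0_\sigma,$$
which gives the first part of (ii). The inclusions $M_\sigma\subset M$ and $F_\sigma\subset F\cup T$ are finely $(d-a-1)$-connected. Since $d-a-1\geq2$, and $d-a-1=a$ for odd $d$, we get (i) and the rest of (ii).

It remains to lift the class. Replacing $(U_\sigma,U_\sigma^0)$ by $(Y_\sigma,Y_\sigma^0)$ changes both the homotopy colimit and its collapsed quotient. The two changes have the same cofibre, the $(|\sigma|-1)$-fold suspension of $U_\sigma/(Y_\sigma\cup U^0_\sigma)$. The resulting square of Thom spectra is therefore a pushout, and hence a pullback. So the class lifts compatibly with the Spivak class of $Y_\sigma$. At the end of the induction, the same argument applied to $Y_+\cup_ZU_0\to X$ gives (iii). ∎

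### 5.3 The last patch

The space $N=Z\cup A_0$ is a closed, finely Poincaré, finely $UV^1$ complex of dimension $n-1$.

**Lemma 5.5.** *Let $P$ be a finite complex over $X$ on which $\nu$ is reducible, and let $N\to P$ be a map over $X$. Suppose $\rho$ lifts to $\Omega_n(Y_+\cup_ZP,A')$, inducing the Spivak class of $Y_+$. Then there is a normal map $(M,\partial M)\to(P,N)$ from a PL manifold which is a fine equivalence on the boundary and has the following property. If $Y_0$ is the union of $M$ and the mapping cylinder of $\partial M\to N$, then $Y=Y_+\cup Y_0$ carries a lift of $\rho$, and $e(Y)=0$.*

*Proof.* Transversality represents the induced class in $\Omega_n(P,N)$ by a manifold $(M,\partial M)$. The obstruction of $\partial M\to N$ is $e(\partial M)-e(N)$. The first term vanishes because $\partial M$ bounds. The second vanishes because $Y_+$ gives a finely Poincaré bordism from $N$ to $A'$, and $e(A)=0$. So we can make $\partial M\to N$ a fine equivalence.

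Now $\partial e(Y)=e(A)=0$, so $e(Y)$ comes from $H_n(X;\mathbb L)$. By Proposition 4.1(c), a twist of $M$ cancels it. ∎

*Proof of Proposition 5.2.* Apply Lemma 5.5 with $P=U_0$. Then do surgery on the interior of $M$ to make $M\to U_0$ finely $\lfloor n/2\rfloor$-connected. This preserves $e(Y)$ and makes $Y$ finely $UV^1$. ∎

## 6 Moving the kernel into one patch

We now assume that the datum satisfies Poincaré duality at a second, *coarse*, scale. There are two settings.

**(I)** There is a $\delta$-$UV^1$ map $X\to B$ over which $(X,A)$ is $\delta$-Poincaré. Coarse means controlled over $B$, and $\mathcal L_n=H_n(B;\mathbb L)$.

**(II)** $X$ is connected and $(X,A)$ is a simple Poincaré pair. Coarse means uncontrolled, with coefficients in $\mathbb Z\pi_1(X)$ and with simple equivalences. Here $\mathcal L_n=L_n^s(\mathbb Z\pi_1(X))$.

In both cases $e(X)$ lies in the relative group of $H_n(A;\mathbb L)\to\mathcal L_n$.

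**Proposition 6.1.** *If $e(X)=0$, there are arbitrarily fine balanced models $Y\to X$ which are coarse equivalences. If $A=\emptyset$ they are patched, with the map of patches coarsely homotopic to $Y\to X$.*

In setting (I) the precise statement is this. Given $\epsilon$, there is $\delta$ depending only on $\epsilon$, $B$, $n$ and $\dim X$ for which the models are $\epsilon$-equivalences over $B$, however fine they are required to be over $X$.

*Proof.* Put $k=\lfloor n/2\rfloor$ and $r=n-k+1$. Start with the model $Y=Y_+\cup Y_0$ of Proposition 5.2.

**Step 1: relative connectivity.** In a homotopy colimit, a relative cell in the term indexed by $\sigma$ has its dimension raised by $|\sigma|-1$. By Lemma 5.4(ii), the map $(Y,Y_0)\to(X,U_0)$ is therefore finely connected through the minimum of the numbers
$$\lfloor d_\sigma/2\rfloor+|\sigma|.$$
These are at least $r$ when $|\sigma|\geq2$, and equal $k+1$ when $|\sigma|=1$. Since $Y_0\to U_0$ is finely $k$-connected, so is $Y\to X$.

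If $n$ is even, then $r=k+1$, and we put $\widehat Y=Y_0$. If $n$ is odd, apply Lemma 5.3 with $q=k+1$ to each top piece $(M_v,F_v)$, $v\in J$. Let $\widehat Y$ be $Y_0$ with the resulting discs attached. In both cases $\widehat Y\to U_0$ is finely $k$-connected, and
$$(Y,\widehat Y)\to(X,U_0)\quad\text{is finely $r$-connected.}\tag{1}$$

For odd $n$ we transfer the new discs to the last patch. Put them in general position, away from $G'_v$. Their double set has dimension at most $2(k+1)-n=1$. Let $Q_v$ be the union of their image with the 2-skeleton of a fine triangulation of $M_v$ minus a collar of $G'_v$.

Up to fine equivalence, $F_v\cup Q_v$ is obtained from $F_v^+$ by attaching small cells of dimension at most 2. Since $U_v^0$ contains the 2-skeleton of $X$, the deformation of $F_v^+$ into $U^0_v$ extends over $Q_v$. Remove a regular neighbourhood of $Q_v$ from $M_v$ and add it to $Y_0$. As $Q_v$ has codimension at least 3, the new pieces and faces are still finely $UV^1$.

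We keep the notation $Y_+$, $Z$, $N$, $Y_0$ for the new pieces. The space $Y$ has not changed, and there are now compatible maps $\widehat Y\to Y_0\to U_0$.

**Step 2: splitting $X$.** Both $Y$ and $X$ are coarsely Poincaré, and $Y\to X$ has degree one and is an equivalence on the boundary. Its kernel complex is therefore coarsely self-dual in dimension $n$. The kernel starts in degree $k$, so $C(X,Y)$ is coarsely equivalent to a complex of dimension at most $r$.

Attach small cells of dimensions between $k+1$ and $r-1$ to $\widehat Y$ to make its map to $U_0$ finely $(r-1)$-connected. Attach the same cells to $Y$, and call the results $\widehat Y^+$ and $Y^+$. By (1), $X$ is obtained from $Y^+$ by attaching the cells of $(U_0,\widehat Y^+)$, which have dimension at least $r$, and further cells of dimension greater than $r$.

Thus $C(X,Y^+)$ starts in degree $r$, and it is still coarsely of dimension at most $r$. The usual folding argument shows that it is coarsely stably free. After wedging trivial $(r-1)$-spheres onto $\widehat Y^+$, we obtain a coarse chain equivalence
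$$E[r]\to C(X,Y^+)$$
with $E$ based and free. In setting (II), choose the basis to make the torsion zero.

Each basis element maps to a coarsely small combination of $r$-cells of $(U_0,\widehat Y^+)$. Joining these cells along coarsely short paths represents it by one disc in $(U_0,\widehat Y^+)$. Attach these $r$-discs as well.

All the cells used in this step have been attached on the side of $\widehat Y$. Let $P$ be the result of attaching them to $Y_0$. Then $P$ maps to $U_0$, so $\nu$ is reducible over $P$. By the Whitehead theorem,
$$Y_+\cup_ZP\to X$$
is a coarse equivalence.

The map $P\to X$ is coarsely 2-connected, since $P$ is obtained from the finely $UV^1$ complex $Y_0$ by attaching cells of dimension at least 4. Since $X$ and $Y_+$ are coarsely Poincaré, the five lemma shows that $(P,N)$ is a coarsely Poincaré pair. In setting (II) it is simple, by additivity of torsion.

**Step 3: surgery.** Apply Lemma 5.5 to $P$. We obtain $(M,\partial M)\to(P,N)$ and a new space $Y$ with $e(Y)=0$. Let $\sigma\in\mathcal L_n$ be the coarse surgery obstruction of $M\to P$ rel boundary.

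By Proposition 4.1(c), the image of $\sigma$ in the relative group is the coarse class $e(Y)-e(X)=0$. So $\sigma$ comes from some $x\in H_n(A;\mathbb L)$. Twist $M$ finely by the image of $-x$ in $H_n(X;\mathbb L)$. This kills $\sigma$ and does not change $e(Y)\in H_n(X,A;\mathbb L)$.

Now do surgery on the interior of $M$ to make $M\to P$ a coarse equivalence, using Theorem 3.1(ii) or Wall [22]. The composite $M\to X$ is coarsely 2-connected. By Theorem 3.2, with $B$ a point in setting (II), it is coarsely homotopic rel boundary to a finely $UV^1$ map.

A manifold is finely Poincaré under any control map, so these operations leave $Y$ finely Poincaré over $X$. They preserve $e(Y)$ by Proposition 4.1(a). Thus $Y$ is a fine balanced model and a coarse equivalence. The pieces $Y_\sigma$, $Y_\sigma^0$ and $Y_0$ exhibit it as patched. ∎

## 7 Passage to the limit

**Theorem 7.1.** *For every datum there is a homology $n$-manifold $V$ with boundary $A$, and a normal map $V\to X$ extending $A\to X$, such that the Spivak class maps to $\rho$ and $u$ pulls back to the canonical structure. In setting (II), if $e(X)=0$, the map can be chosen to be a simple homotopy equivalence.*

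*Proof.* We follow the limit argument of [2]. Put $X_0=X$. Let $X_1$ be a fine balanced model, given by Proposition 5.2, or by Proposition 6.1 for the last assertion.

A model is itself a datum: use an inverse $A\to\partial X_1$ of the boundary equivalence, and the pulled-back cover. If it is fine enough, it satisfies the hypotheses of Proposition 6.1 in setting (I), with $B=X_0$. Iterating, we obtain $p_j\colon X_j\to X_{j-1}$ and $a_j\colon A\to X_j$ such that:

- $X_j$ is a balanced model of $X_{j-1}$ with control $\delta_j$;
- for $j\geq2$, $p_j$ is an $\epsilon_j$-equivalence over $X_{j-2}$.

Once $X_{j-1}$ has been built, we can choose $\epsilon_{j+1}$ and then $\delta_j$ as small as we please.

Fix $c>0$ and embed $X_0$ in $\mathbb R^\ell$, with $\ell\geq 2n+1$. Inductively, choose a regular neighbourhood $W_{j-1}$ of $X_{j-1}$ whose deformation to $X_{j-1}$ has tracks smaller than $c2^{-j}$. Embed $X_j$ in its interior, within $c2^{-j}$ of $p_j$, and take $W_j\subset\operatorname{int}W_{j-1}$. Choose $\delta_j,\epsilon_j<c2^{-j}$ in the Euclidean metric.

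For $j\geq2$, the inclusion $W_j\subset W_{j-1}$ is then an equivalence of size $O(c2^{-j})$. By the estimated homotopy extension theorem, there is a strong deformation retraction of $W_{j-1}$ to $W_j$ with tracks of size $O(c2^{-j})$. These deformations concatenate uniformly. So
$$X_\infty=\bigcap_jW_j$$
is a strong deformation retract of each $W_j$, $j\geq1$, by a deformation of size $O(c2^{-j})$. In particular $X_\infty$ is a compact ENR. The maps $a_j$ converge to a map $a_\infty\colon A\to X_\infty$. Let $V$ be its mapping cylinder, also a compact ENR.

The pair $(X_\infty,A)$ is equivalent to $(X_j,A)$ with control $O(c2^{-j})$. It is therefore Poincaré over $X_\infty$ at every scale. The same holds for $(V,A)$ over $V$, because $V$ is the union of a collar on the homology manifold $A$ and an arbitrarily thin mapping cylinder.

Hence cap product gives isomorphisms $H_c^{n-q}(O)\cong H_q(O)$ for all open sets $O\subseteq V\setminus A$. Comparing $O$ with $O\setminus\{x\}$ gives
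$$H_q(O,O\setminus\{x\})\cong H^{n-q}(\{x\}).$$
So $V$ is a homology manifold with boundary $A$.

The equivalences $V\simeq X_j$ carry the Spivak classes to one another. Over $W_1$, the space $V$ is finely equivalent to $X_j$ for large $j$, and $e(X_j)=0$. Since $V\to W_1$ is a homotopy equivalence, $e(V)=0$ in $H_n(V,A;\mathbb L)$. So $u$ pulls back to the canonical structure.

Finally, the $p_j$ with $j\geq2$ are simple, being fine equivalences of $UV^1$ complexes. The equivalence $W_j\to X_\infty$ is simple for large $j$, since it becomes arbitrarily fine [4]. This gives the last assertion. ∎

By taking $c$ and the $\epsilon_j$ small, we can make $V$ as finely equivalent to the first model $X_1$ over $X$ as we wish.

## 8 Homology manifold bordism

**Theorem 8.1.** *The canonical structures define an isomorphism $\Omega_n^{H,i}(K)\cong\pi_n(MH_i\wedge K_+)$ for $n\geq6$. There is a map $MSTOP\to MH_i$ which is an equivalence after inverting $i$.*

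*Proof.* A closed homology manifold $Y\to K$ of index $i$ determines the composite
$$S^n\xrightarrow{\ \rho\ }Y^\nu\to MH_i\wedge K_+.$$
By Corollary 4.2 its homotopy class is a bordism invariant, and it is additive under disjoint union.

Every element of $\pi_n(MH_i\wedge K_+)$ comes from a class $\rho\in\Omega_n(X)$, where $X$ is a finite complex of dimension at most $n$ over $BH_i\times K$. By Lemma 2.3 this is a datum with empty boundary. Theorem 7.1 produces a homology manifold representing the element. So the map is onto.

Suppose the invariant of $A^n\to K$ vanishes. The space $A$ has the homotopy type of a finite $n$-complex. So $A\to BH_i\times K$ factors through a finite complex $X$ of dimension at most $n+1$ in which the Spivak class of $A$ dies. That class is then the boundary of some $\rho\in\Omega_{n+1}(X,A)$. This is a datum of dimension $n+1\geq7$, and Theorem 7.1 produces a null-bordism of index $i$ over $K$. So the map is injective.

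The last assertion follows from Lemma 2.2 and the Thom isomorphism. ∎

## 9 Steenrod's problem

**Theorem 9.1.** *For each $n\geq6$ there is an odd $D_n$ such that $\Omega_n^{H,i}(K)\to H_n(K;\mathbb Z)$ is onto whenever $D_n\mid i$. For any $i$, if $z$ is in the image then $iz$ lifts to $ko_n(K)[1/2]$.*

*Proof.* By Theorem 8.1, it suffices for the first assertion to show that the Thom class $MH_i\to H\mathbb Z$ induces a surjection on $n$-dimensional homology at each prime.

At 2 this follows from the map $MSO\to MSTOP\to MH_i$, since an odd multiple of every class is carried by a smooth manifold [21].

Let $p$ be odd. By the theorem of Mahowald, as proved by Cohen, May and Taylor [23], $H\mathbb Z$ is the Thom spectrum of a spherical fibration over $\Omega^2(S^3\langle3\rangle)$. This space is simply connected with finite homotopy groups, so it is the product of its primary parts. Let $W_p$ be a finite homology truncation of its $p$-primary part through degree $n$. Then $W_p^\nu\to H\mathbb Z$ is $p$-locally $n$-connected. It therefore induces a $p$-local surjection on $n$-dimensional homology for every $K$.

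The reduced homology of $W_p$ is a finite $p$-group. Hence the identity of the finite spectrum $W_p^\nu/S^0$ has order $p^{a}$ for some $a=a(p)$. There is consequently a map
$$g\colon W_p^\nu\to S^0$$
of degree $p^a$ on the bottom cell. For all but finitely many $p$, the space $W_p$ is a point and $a=0$. Put $D_n=\prod_p p^{a(p)}$.

Suppose $D_n\mid i$. The composite of $(i/p^a)g$ with the unit $S^0\to\mathbb L^\bullet$ has degree $i$. Its image in $\widehat{\mathbb L}$ agrees with the normal Thom class on the bottom cell, because $i\equiv1\pmod8$. It then agrees on all of $W_p^\nu$, because $W_p^\nu/S^0$ is $p$-primary and $\widehat{\mathbb L}$ is 2-primary. So we have an $H$-structure of index $i$ over $W_p$. Thus $W_p^\nu\to H\mathbb Z$ factors through $MH_i$, which proves surjectivity at $p$.

For the second assertion, the canonical structure $u$ of $Y$ factors through the connective cover of $\mathbb L^\bullet$, which is $ko[1/2]$ after inverting 2. The class $u\cap\rho$ lifts $i[Y]$. ∎

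**Example 9.2.** For $n=7$ only $p=3$ contributes, and $W_3$ is the Moore space $S^4\cup_3e^5$. So we can take $D_7=3$, and every 7-dimensional class is carried by a homology manifold of index 9.

Thom's class in $H_7(B(\mathbb Z/3\times\mathbb Z/3);\mathbb Z)$ has nonzero image, of order 3, under the dual of $\beta P^1$. This operation is the first differential in the spectral sequence for $ko$ at 3. Thom's class is therefore carried by a homology manifold of index $i$ if and only if $3\mid i$.

## 10 The surgery exact sequence

Let $X$ be a connected oriented simple Poincaré complex of formal dimension $n\geq6$. The canonical structure defines a map $\eta\colon\mathcal S^H(X)\to\mathcal N^H(X)$, by Corollary 4.2. The invariant of Section 4 defines a map $\mathcal N^H(X)\to L_n^s(\mathbb Z\pi)$, $u\mapsto e_u(X)$. The exactness asserted in the introduction means the following.

**Theorem 10.1.** *The image of $\eta$ is $\{u\mid e_u(X)=0\}$. Each nonempty fibre of $\eta$ is a torsor under the cokernel $\mathcal C$ of the assembly map $H_{n+1}(X;\mathbb L)\to L^s_{n+1}(\mathbb Z\pi)$.*

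*Proof.* If $u$ is the canonical structure of a homology manifold, then $e_u(X)$ is the assembly of zero. The converse is Theorem 7.1.

Let $V,V'\to X$ have the same invariant $u$, and put $A=V\sqcup(-V')$. The double mapping cylinder makes $(X,A)$ a simple Poincaré pair and a datum of dimension $n+1$. Its invariant $e$ has zero boundary in $H_n(A;\mathbb L)$. It therefore lies in the cokernel of $H_{n+1}(A;\mathbb L)\to L^s_{n+1}(\mathbb Z\pi)$, which is $\mathcal C$. Call it $d(V,V')$. Gluing cylinders gives
$$d(V,V')+d(V',V'')=d(V,V'').$$

If $V$ and $V'$ are $s$-cobordant over $X$, the canonical structure of the $s$-cobordism is the pull-back of $u$, since it is so on one end. Hence $d(V,V')=0$. Conversely, if $d(V,V')=0$, Theorem 7.1 produces an $s$-cobordism.

It remains to realize a given $y\in L^s_{n+1}(\mathbb Z\pi)$. In Step 3 of Proposition 6.1, act on the simple equivalence $M\to P$ by $y$, using Wall realization rel boundary [22], before applying Theorem 3.2. We obtain two balanced models joined by a finely Poincaré bordism, whose surgery obstruction over $X\times I$ is $y$. Pass to limits $V$ and $V'$ finely equivalent to these models.

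The result is a finely Poincaré bordism $Q$ from $V$ to $V'$. The class $e(Q)\in H_{n+1}(X,A;\mathbb L)$ has zero boundary. It therefore vanishes, because $H_{n+1}(A;\mathbb L)\to H_{n+1}(X;\mathbb L)$ is onto. By Proposition 4.1(c), $d(V,V')$ is the class of $-y$. ∎

If $X$ is itself a homology manifold, its canonical structure identifies $\mathcal N^H(X)$ with $H_n(X;\mathbb L)$. By Proposition 4.1(b), the last map of the sequence is then assembly, up to sign. So the classification stated in [2] holds for every closed homology manifold of dimension at least 6.
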